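# Smooth center manifolds and almost global existence for the periodic capillary jet

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the periodic axisymmetric capillary jet, Shao and Yang constructed a center invariant *set* on which solutions of size $\varepsilon$ live for a time $\gtrsim\varepsilon^{-1}$. They left open the existence of a center *manifold*, and they conjectured a lifespan $\varepsilon^{-N}$ for every $N$. We construct center, center-stable and center-unstable manifolds of any prescribed finite smoothness, for every unstable radius and without axial symmetry. We then prove the conjectured lifespan for axisymmetric solutions and almost every radius.

## 1. Introduction

### 1.1. The equations

An irrotational ideal fluid occupies $\mathcal D=\{r<R(t,\theta,x)\}$, where $(\theta,x)\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Integrals in $\theta$ and $x$ are normalized. Fix $0<\rho<1$ and put $h=(R^2-\rho^2)/2$. Let $\Psi$ be the velocity potential and $\psi$ its trace. Write $\bar\nabla$ for the gradient in space and $\nabla=(\partial_\theta,\partial_x)$. On $r=R$ set
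$$B=\Psi_r,\qquad \beta=B/R,\qquad V=(r^{-2}\Psi_\theta,\Psi_x),\qquad \mathcal G\psi=RB-V\cdot\nabla h .$$
Thus $\int\phi\,\mathcal G\psi=\int_{\mathcal D}\bar\nabla\Phi\cdot\bar\nabla\Psi$ for every $\Phi$ with trace $\phi$. The area of the surface is $\int(R^2+R^{-2}h_\theta^2+h_x^2)^{1/2}$, and its variational derivative in $h$ is the mean curvature $\mathcal K(h)$. The equations for $u=(h,\psi)$ are
$$\dot u=F(u):=\Big(\mathcal G\psi,\ -\tfrac12|\bar\nabla\Psi|^2+\beta\,\mathcal G\psi-\mathcal K(h)\Big).\tag{1}$$

We take $\psi$ modulo constants and use its mean-zero representative. The constant does not affect the motion and is recovered by a quadrature. For $\theta$-independent $u$, (1) is the system of [1], with $h$ in place of $R-\rho$.

As in [1], let $X^s=H^{s+1}\times H^{s+1/2}$. A *solution in $X^s$* is bounded in $X^s$ and Lipschitz in time with values in $X^{s-3/2}$. Let $X^s_{\rm ax}$ be the subspace of $\theta$-independent states with $\int h=0$. The last condition is conserved, and says that $\rho$ is the radius of the cylinder of equal volume.

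On the Fourier mode $\xi=(l,n)\ne0$, the operator $L=dF(0)$ is
$$\begin{pmatrix}0&g_\xi\\-\kappa_\xi&0\end{pmatrix},\qquad g_\xi=\frac{\rho|n|I_l'(\rho|n|)}{I_l(\rho|n|)}\simeq|\xi|,\qquad \kappa_\xi=\frac{l^2+\rho^2n^2-1}{\rho^3},$$
with $g_{(l,0)}=|l|$. It vanishes on the mode $\xi=0$. The modes $l=0$, $0<|n|<1/\rho$ carry the finite-dimensional unstable and stable spaces $E^+$ and $E^-$. The other modes form the center space $E^c$. Let $\Pi^\pm,\Pi^c$ be the projections, let $\Pi'=1-\Pi^+$, and let $\mu$ be the smallest positive eigenvalue of $L$.

### 1.2. Previous results

Local well-posedness is due to Huang–Karakhanyan [2] in the axisymmetric case and to Yang [3] in general. Shao–Yang [1] constructed stable and unstable manifolds for the axisymmetric jet. Independently, Shatah–Zeng [4] did so for a broad class of quasilinear equations, including capillary water waves. These manifolds consist of exponentially decaying solutions.

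For the center directions, the best result I know is [1, Theorem 1.5]. For axisymmetric periodic jets and $s>13/2$, it gives a locally invariant *set* in $X^s$ with the following properties. It is tangent to $E^c$, it contains all small global orbits, and its orbits of size $\varepsilon$ have lifespan $\gtrsim\varepsilon^{-1}$. Two problems are left open.

* The set is not shown to be a manifold, and [1, Remark 1.6] suggests that the difficulty is intrinsic.
* In [1, §1.6], the lifespan $\varepsilon^{-2}$ is asserted without proof, and the lifespan $\varepsilon^{-N}$ is conjectured.

For gravity-capillary waves near a flat, linearly stable surface, almost global existence is due to Berti–Delort [5] and Berti–Maspero–Murgante [6].

### 1.3. New results

**Theorem A.** *Let $0<\rho<1$, let $m\ge1$ be an integer, and put $s_m=3m+3$. There are a neighborhood $U$ of $0$ in $X^{s_m}$ and maps*
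$$f^{cs}:E^c\oplus E^-\to E^+,\qquad f^{cu}:E^c\oplus E^+\to E^-,\qquad f^c:E^c\to E^+\oplus E^- ,$$
*defined near $0$, of class $C^{m,1}$ for the $X^{s_m}$ norm, and vanishing at $0$ with their first derivatives. Their graphs $M^{cs},M^{cu},M^c\subset U$ have the following properties.*

*(a) $M^c=M^{cs}\cap M^{cu}$. A solution that meets one of these manifolds stays on it, in both time directions, as long as it stays in $U$.*

*(b) If a solution stays in $U$ for $0\le t\le T$, then*
$$\|\Pi^+u(0)-f^{cs}(\Pi'u(0))\|\le Ce^{-\mu T/2}.$$
*The symmetric statement holds for $M^{cu}$ and negative times. In particular, a solution that stays in $U$ for all $t\geq0$ lies on $M^{cs}$, and one that stays in $U$ for all $t\in\mathbb R$ lies on $M^c$.*

The spaces $E^\pm$ consist of axisymmetric trigonometric polynomials with mean zero. So the graphs restrict to $C^{m,1}$ graphs in $X^s$, in its axisymmetric subspace, and in $X^s_{\rm ax}$, for every $s\ge s_m$. Since $s_1=6$, this covers the whole range of [1].

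**Theorem B.** *Let $M^{cs}$ and $M^c$ be given by Theorem A, for any fixed $m$. Assume one of the following.*

*(i) $\rho$ belongs to a certain set of full measure in $(0,1)$, and $N>0$ is arbitrary.*

*(ii) $1/\rho\notin\mathbb N$ and $0<N<2$.*

*Then for every sufficiently large $s\in\frac32\mathbb N$ there are $\varepsilon_0,C>0$ with this property. If $u_0\in M^{cs}\cap X^s_{\rm ax}$ and $\|u_0\|_{X^s}=\varepsilon\le\varepsilon_0$, then the solution exists, stays on $M^{cs}$, and satisfies*
$$\|u(t)\|_{X^s}\le C\varepsilon\qquad\text{for }0\le t\le\varepsilon^{-N}.$$
*If $u_0\in M^c\cap X^s_{\rm ax}$, the same holds on $M^c$ for $|t|\le\varepsilon^{-N}$.*

Theorem B needs no parity assumption and loses no derivatives. Center manifolds depend on a cut-off, and ours differs from that of [1], so we make no claim about their particular set. We do not treat the infinitely long jet.

**Method.** For Theorem A we leave the quasilinear terms untouched. We add a weak damping that vanishes near $0$ and keeps a high norm bounded. Differences of solutions then grow slowly in lower norms. The damping uses a mode-by-mode cut-off, a device from the theory of inertial manifolds (see [7]). The energies follow Kato's method, as in [4], and use the good unknown as in [8].

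For Theorem B we split the frequencies at a small negative power of $\varepsilon$, as is customary in normal form theory (see [9]). Low modes are controlled by purely formal Birkhoff integrals. High modes are controlled by symplectic pairing with WKB solutions of the linearized equation, which involves no small divisors. No result of [1] is used.

## 2. Structure of the equation

### 2.1. Norms

Put $Y^j=X^{3j/2}$, and fix $\nu>0$, to be chosen in §3. On the mode $\xi\neq0$ use the norm
$$|(\hat h,\hat\psi)|_\xi^2=\begin{cases}|\kappa_\xi||\hat h|^2+g_\xi|\hat\psi|^2,&\kappa_\xi\ne0,\\ \nu^2|\hat h|^2+g_\xi^2|\hat\psi|^2,&\kappa_\xi=0,\end{cases}$$
and on the mode $0$ use $|\hat h|$. Let $\Lambda_\xi=(g_\xi\kappa_\xi)^{1/2}\simeq|\xi|^{3/2}$ if $\kappa_\xi>0$, and $\Lambda_\xi=1$ for the finitely many other $\xi$. We norm $Y^j$ by
$$\|w\|_j^2=\sum_\xi\Lambda_\xi^{2j}|\hat w(\xi)|_\xi^2.$$
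Then $L$ is skew-adjoint on the modes with $\kappa_\xi>0$ and self-adjoint on those with $\kappa_\xi<0$. The splitting $E^+\oplus E^c\oplus E^-$ is orthogonal, and
$$\langle Lw,w\rangle_j\ge\mu\|w\|_j^2\ \text{ on }E^+,\qquad \langle Lw,w\rangle_j\le\tfrac\nu2\|w\|_j^2\ \text{ on }E^c\oplus E^-.\tag{2}$$
The forms $\langle Lw,w\rangle_j$ and $\|w\|_{j+1}^2-\|Lw\|_j^2$ involve only finitely many modes. All the norms agree on $E^\pm$, where we omit the index.

### 2.2. Analyticity and linearization

**Lemma 1.** *There is a complex ball $\mathcal B\subset Y^1$ about $0$ such that, for every integer $j\ge0$, the maps $F:\mathcal B\cap Y^{j+1}\to Y^j$ and $B,V:\mathcal B\cap Y^{j+1}\to H^{1+3j/2}$ are analytic. Moreover*
$$\|F(u)-Lu\|_j\le C_j\|u\|_1\|u\|_{j+1},\qquad \|d^2F(u)(w,w)\|_j\le C_j\|w\|_1\|w\|_{j+1},\tag{3}$$
*the second for $\|u\|_{j+1}\le1$. The operator $\mathcal G:H^{1/2}\to H^{-1/2}$ is analytic in $h\in H^{5/2}$ near $0$.*

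*Proof.* Let $\mathcal D_0$ be the straight cylinder. Extend the boundary displacement $(R-\rho)e_r\in H^{5/2}$ linearly to $H^3(\mathcal D_0)\subset C^1$ and add the identity. For small real $h$ this gives a diffeomorphism $\mathcal D_0\to\mathcal D$. It turns Laplace's equation into $\operatorname{div}(\mathsf P\bar\nabla\,\cdot)=0$, where $\mathsf P-I\in H^2(\mathcal D_0)$ is small and analytic in $h$.

The algebra $H^2(\mathcal D_0)$ multiplies $L^2$ and $H^{3/2}$. By a Neumann series, the solution operator of the Dirichlet problem is analytic in $h$, both as a map $H^{1/2}\to H^1(\mathcal D_0)$ and as a map $H^2\to H^{5/2}(\mathcal D_0)$. The first fact gives the claim on $\mathcal G$. The second shows that the trace of $\bar\nabla\Psi$ is analytic from $Y^1$ to $H^1$. On $\mathbb T^2$, the space $H^{3/2}$ is an algebra, $H^{3/2}\cdot H^1\subset H^1$, and $H^1\cdot H^1\subset H^{1/2}$. This proves analyticity for $j=0$.

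Let $F_p$ be the Taylor term of degree $p$. Its multilinear form has norm at most $C^p$ from $Y^1$ to $Y^0$, and it commutes with translations of $\mathbb T^2$. Let $S_q$ be the projection on $|\xi|\le2^q$, with $S_{-1}=0$. Then
$$F_p(u)=\sum_{q\ge0}\big(F_p(S_qu)-F_p(S_{q-1}u)\big).$$
The $q$-th term has spectrum in $|\xi|\le p2^q$ and $Y^0$ norm at most $pC^p\|u\|_1^{p-1}\|(S_q-S_{q-1})u\|_1$. For $j>0$, dyadic summation gives
$$\|F_p(u)\|_j\le C_j\,p^{1+3j/2}C^p\|u\|_1^{p-1}\|u\|_{j+1}.$$
Summing in $p$ gives analyticity and the first bound in (3). After shrinking $\mathcal B$, the second follows from Cauchy's estimate for $z\mapsto F(u+zw)$ on $|z|\le c/\|w\|_1$. The same argument applies to $B$ and $V$. ∎

Write $A=A(u)=dF(u)$ and $\mathcal K'=d\mathcal K(h)$. For a variation $w=(\zeta,\pi)$, the good unknown is $\phi=\pi-\beta\zeta$.

**Lemma 2.** *There is an analytic, translation-equivariant map $e:Y^2\to H^1$, defined near $0$ and with $e(0)=0$, such that*
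$$(Aw)_1=\mathcal G\phi-\nabla\cdot(V\zeta),\qquad (Aw)_2-\beta(Aw)_1=-\mathcal K'\zeta-V\cdot\nabla\phi+e\zeta,\tag{4}$$
*the second identity modulo constants.*

*Proof.* By density we may take $u$ and $w$ smooth. The variation of $R$ is $\zeta/R$, so the variation $\Phi$ of $\Psi$ is the harmonic extension of $\phi$. Vary the identity $\int f\,\mathcal G\psi=\int_{\mathcal D}\bar\nabla f\cdot\bar\nabla\Psi$, with $f$ fixed and independent of $r$ near the surface. The result is $\int f\,\mathcal G\phi+\int\zeta V\cdot\nabla f$, which is the first formula.

On the surface, $\bar\nabla\Psi\cdot\bar\nabla\Phi=V\cdot\nabla\phi+R^{-1}\Phi_r\,\mathcal G\psi$. The variation of $\beta$ is $R^{-1}(\Phi_r+\zeta\,\partial_r(\Psi_r/r))$. The terms containing $\Phi_r$ cancel, and the second formula follows with
$$e=R^{-1}\Big(\mathcal G\psi\ \partial_r(\Psi_r/r)-\tfrac12\partial_r|\bar\nabla\Psi|^2\Big).$$
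For $u\in Y^2$, the Cartesian components of $\bar\nabla\Psi$ are harmonic with traces in $H^{5/2}$. Applying Lemma 1 to them shows that the trace of $\bar\nabla^2\Psi$ is analytic with values in $H^1$. Hence so is $e$. ∎

Let
$$\mathcal H=\tfrac12\int_{\mathcal D}|\bar\nabla\Psi|^2+\text{Area}-\rho^{-1}\text{Volume},\qquad \sigma(w,w')=\int(\zeta\pi'-\pi\zeta').$$
The variation of the kinetic energy is $\int(\phi\,\mathcal G\psi+\frac12|\bar\nabla\Psi|^2\zeta)$. Hence $d\mathcal H(u)w=\sigma(F(u),w)$ for mean-zero $w$. Differentiating once more,
$$\sigma(Aw,w')+\sigma(w,Aw')=0\qquad\text{for mean-zero }w,w'.\tag{5}$$
Take $w'$ to be a single Fourier mode, and treat the mean of $w$ directly by Lemma 1. Since $Aw$ has mean zero, we get for each $\xi$
$$\big|\big((A(u)-L)w\big)^\wedge(\xi)\big|\le C_\xi\|u\|_1\|w\|_0.\tag{6}$$

### 2.3. Energies

**Lemma 3.** *Let $k\ge3$ and let $u$ be small in $Y^k$.*

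*(a) For $0\le b\le k-1$ there is a bounded symmetric form $Q_b(u)$ on $Y^b$, analytic in $u\in Y^{k-1}$, with $Q_b(0)=\langle\cdot,\cdot\rangle_b$ and*
$$|Q_b(u)(Aw,w)-\langle Lw,w\rangle_b|\le C\|u\|_k\|w\|_b^2\qquad(w\in Y^{b+1}).\tag{7}$$

*(b) There is an analytic function $\mathcal E(u)=\|u\|_k^2+O(\|u\|_k^3)$ near $0\in Y^k$ such that*
$$\tfrac12d\mathcal E(u)F(u)=\langle Lu,u\rangle_k+O(\|u\|_k^3)\qquad(u\in Y^{k+1}).\tag{8}$$
*In particular, $\mathcal E$ is convex near $0$.*

*Proof.* Put $Q(u)(w,w)=\int\phi\,\mathcal G\phi+\int\zeta\,\mathcal K'\zeta$. By Lemma 1 this form is bounded on $Y^0$ and analytic in $u\in Y^1$. By (4),
$$Q(u)(Aw,w)=-\int\mathcal G\phi\ V\cdot\nabla\phi+\int\mathcal G\phi\ e\zeta-\int\mathcal K'\zeta\ \nabla\cdot(V\zeta).$$
We claim that each term is $O(\|u\|_2\|w\|_0^2)$. Note that $h\in H^4\subset C^2$ and $V\in H^{5/2}\subset W^{1,\infty}\cap W^{2,4}$.

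For the first term, cut off $V_1\partial_\theta+V_2\partial_x+(V\cdot\nabla R)\partial_r$ so that it vanishes near the axis. This gives a Lipschitz field $\mathsf X$ tangent to the surface. With $\Phi$ the harmonic extension of $\phi$,
$$\int\mathcal G\phi\ V\cdot\nabla\phi=\int_{\mathcal D}\bar\nabla\Phi\cdot\bar\nabla(\mathsf X\Phi)=\int_{\mathcal D}\Big(\partial_i\mathsf X_j\,\partial_i\Phi\,\partial_j\Phi-\tfrac12\operatorname{div}\mathsf X\,|\bar\nabla\Phi|^2\Big).$$
This is $O(\|V\|_{W^{1,\infty}}\|\phi\|_{H^{1/2}}^2)$.

For the second term, use $H^1\cdot H^1\subset H^{1/2}$.

For the third, $\mathcal K'\zeta=-\nabla\cdot(\mathsf M\nabla\zeta)+c\zeta$ with $\mathsf M$ symmetric and Lipschitz and $c$ bounded. Integrate $\mathsf M\nabla\zeta\cdot(V\cdot\nabla)\nabla\zeta$ by parts, and bound $\zeta\nabla^2V$ in $L^2$ using $H^1\subset L^4$. This proves the claim.

Now set
$$Q_b(u)(w,w)=Q(u)(A^bw,A^bw)+\mathfrak b(w,w),\qquad \mathfrak b(w,w)=\|w\|_b^2-Q(0)(L^bw,L^bw).$$
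Since $A^b$ commutes with $A$, the claim bounds the contribution of the first term to $Q_b(u)(Aw,w)$. The form $\mathfrak b$ involves finitely many modes, and $\mathfrak b(Lw,w)=\langle Lw,w\rangle_b$. So (6) gives (7).

Finally, set
$$\mathcal E(u)=Q_{k-1}(u)(F(u),F(u))+\|u\|_k^2-\|Lu\|_{k-1}^2.$$
By (7) with $w=F(u)$, half the derivative of the first term along $F$ is $\langle LF,F\rangle_{k-1}+O(\|u\|_k^3)$. All the remaining forms involve finitely many modes. In them we may replace $F(u)$ by $Lu$ with a cubic error, and this gives (8). ∎

## 3. Proof of Theorem A

Put $k=2m+1$, so that $Y^{k+1}=X^{s_m}$. Put $\gamma=\mu/(2m+2)$ and $\nu=\gamma/64$. The number $\delta>0$ will be small. Constants do not depend on $\delta$ unless they are written $C_\delta$.

### 3.1. The damped equation

Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $|\chi_0'|\le2$. Define
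$$\widehat{\chi(u)}(\xi)=\chi_0\big(\delta^{-1}\Lambda_\xi^{k+1}|\hat u(\xi)|_\xi\big)\,\hat u(\xi),$$
and consider
$$\dot u=\tilde F(u):=F(u)-\nu\,(u-\chi(u)).\tag{9}$$
This agrees with (1) when $\|u\|_{k+1}\le\delta$. The map $u\mapsto u-\chi(u)$ is $5$-Lipschitz in every $Y^j$. Since $\sum\Lambda_\xi^{-2}<\infty$, we have $\|\chi(u)\|_k\le C\delta$ for all $u$.

On the mode $\xi$, the $q$-th derivative of $\chi$ is bounded by $C_\delta\Lambda_\xi^{(k+1)(q-1)}$. Put $b_j=k+1-2j$. With derivatives taken mode by mode, it follows that
$$\|d^q\chi(u)(w_1,\dots,w_q)\|_{b_j}\le C_\delta\prod_i\|w_i\|_{b_{j_i}}\qquad\text{if }j_1+\dots+j_q=j.\tag{10}$$

By (2) and (8),
$$\tfrac12d\mathcal E(u)\tilde F(u)\le C\|\Pi^+u\|^2-\tfrac\nu2\|u\|_k^2+C\delta\|u\|_k+C\|u\|_k^3.$$
So there are a large $C_1$ and a small $c_1$ such that, for $u\in Y^{k+1}$,
$$d\mathcal E(u)\tilde F(u)\le0\qquad\text{if }\ \|\Pi^+u\|\le3\delta\ \text{ and }\ \tfrac12C_1\delta\le\|u\|_k\le c_1.\tag{11}$$
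We take $C_1$ so large that $\|u\|_{k+1}\le2\delta$ implies $\|u\|_k\le C_1\delta/2$.

Call a solution of (9) in $Y^k$ *small* if $\|u(t)\|_k\le2C_1\delta$ throughout. Call it *trapped* if it is small and defined for all $t\ge0$.

**Lemma 4.** *If $\|u_0\|_{k+1}\le2\delta$ and $\|\Pi^+u_0\|\le\delta$, then (9) has a small solution with data $u_0$. It is defined for all $t\ge0$, or up to a time at which $\|\Pi^+u\|=2\delta$. Small solutions are unique, and on bounded time intervals they depend Lipschitz continuously on the data in the $Y^{k-1}$ norm.*

*Proof.* We use the implicit Euler scheme $u_{i+1}=u_i+\tau\tilde F(u_{i+1})$. Thus $u_{i+1}$ is a fixed point of
$$v\mapsto(1-\tau L)^{-1}\big(u_i+\tau(\tilde F(v)-Lv)\big).$$
For small $\tau$, the operators $(1-\tau L)^{-1}:Y^j\to Y^j$ and $\tau(1-\tau L)^{-1}:Y^{j-1}\to Y^j$ have norm at most $2$. If $\|u_i\|_k$ is small, the map is therefore a contraction of the ball $\|v\|_k\le4\|u_i\|_k$. By (3) it also preserves the bound $\|v\|_{k+1}\le4\|u_i\|_{k+1}$. So $u_{i+1}$ exists and lies in $Y^{k+1}$. Convexity gives
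$$\mathcal E(u_{i+1})-\mathcal E(u_i)\le\tau\,d\mathcal E(u_{i+1})\tilde F(u_{i+1}).$$

Suppose that $\mathcal E(u_i)\le(C_1\delta)^2$ and $\|\Pi^+u_i\|\le2\delta$. Then $\|\Pi^+u_{i+1}\|\le3\delta$ for small $\tau$. If $\mathcal E(u_{i+1})>(C_1\delta)^2$, then (11) would give $\mathcal E(u_{i+1})\le\mathcal E(u_i)$, a contradiction. So the energy bound persists until $\|\Pi^+u_i\|$ exceeds $2\delta$.

The piecewise linear interpolants are bounded in $Y^k$ and uniformly Lipschitz in $Y^{k-1}$. As $\tau\to0$, a subsequence converges in $C_{\rm loc}Y^{k-1}$ to the required solution.

If $u$ and $u+w$ are small solutions, (3) gives
$$\|\dot w-A(u)w\|_{k-1}\le C\|w\|_1\|w\|_k+5\nu\|w\|_{k-1}\le6\nu\|w\|_{k-1}.\tag{12}$$
Now (7) and Gronwall's inequality for $Q_{k-1}(u)(w,w)$ give the last assertion. ∎

The same scheme works for (1), with any $k\ge3$ and with the data approximated by trigonometric polynomials. In that case (8) gives $\mathcal E(u_{i+1})-\mathcal E(u_i)\le C\tau\mathcal E(u_{i+1})$. We obtain the following form of local well-posedness (compare [2, 3]).

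**(LWP)** *Small data $u_0\in Y^k$ give a unique small solution of (1) on $[0,1]$, with $\|u(t)\|_k\le C_0\|u_0\|_k$. By uniqueness, axial symmetry is preserved.*

### 3.2. A linear estimate

Let $u$ be a small solution and $0\le b\le k-1$. Let $w$ be bounded in $Y^k$ and Lipschitz in $Y^{k-1}$, with
$$\|\dot w-A(u)w\|_b\le6\nu\|w\|_b+f(t).\tag{13}$$
Put $P=\|\Pi^+w\|$ and $Z=Q_b(u)(\Pi'w,\Pi'w)^{1/2}$. By (6) and Lemma 1, the commutator $[\Pi^+,A]=[\Pi^+,A-L]$ is $O(\delta)$ on $Y^b$. Also $\|\dot u\|_{k-1}\le C\delta$. So for small $\delta$, (2) and (7) give, almost everywhere,
$$\dot P\ge\mu P-\tfrac\gamma8(P+Z)-f,\qquad \dot Z\le\tfrac\gamma8(P+Z)+2f.\tag{14}$$

**Lemma 5.** *Suppose in addition that $u$ is trapped, that $w$ is bounded on $[0,\infty)$, and that $f=Ke^{\gamma't}$ with $\gamma\le\gamma'\le\mu/2$. Then*
$$\|w(t)\|_b\le C\big(\|\Pi'w(0)\|_b+K\big)e^{\gamma't}.$$

*Proof.* Let $S=\sup_te^{-\gamma't}(P+Z)$, which is finite. Integrate the first inequality of (14) backward from $+\infty$, with the factor $e^{-\mu t}$. Integrate the second forward from $0$. This gives
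$$e^{-\gamma't}P\le\tfrac2\mu\big(\tfrac\gamma8S+K\big),\qquad e^{-\gamma't}Z\le Z(0)+\tfrac18S+\tfrac2\gamma K.$$
Add these and absorb $S$. ∎

### 3.3. The graph

Let $y\in E^c\oplus E^-$ with $\|y\|_{k+1}<\delta$. We claim that some $p\in E^+$ with $\|p\|\le\delta$ makes the solution with data $y+p$ trapped.

Suppose not. By Lemma 4, each of these solutions reaches $\|\Pi^+u\|=\delta$ at a first time $T(p)\ge0$. At that time
$$\tfrac d{dt}\|\Pi^+u\|\ge(\mu-\nu)\delta-C\delta^2>0,$$
because $u-\chi(u)$ multiplies each mode by a number in $[0,1]$. Hence $T$ is continuous, and $p\mapsto\Pi^+u(T(p))$ retracts a finite-dimensional ball onto its boundary. This contradicts Brouwer's theorem.

By (12) and Lemma 5, any two trapped solutions satisfy
$$\|u(t)-\tilde u(t)\|_{k-1}\le Ce^{\gamma t}\|\Pi'(u(0)-\tilde u(0))\|_{k-1}.\tag{15}$$
So there is exactly one trapped solution $u_y$ with $\Pi'u_y(0)=y$. Define $f^{cs}(y)=\Pi^+u_y(0)$.

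### 3.4. Smoothness

Let $\Delta$ be the forward difference in $y$ with step $v$. Suppose that $y,\dots,y+jv$ lie in the ball above, and put $\mathsf d=\|v\|_{k+1}e^{\gamma t}$. We prove by induction that
$$\|\Delta^ju_y(t)\|_{b_j}\le C_\delta\,\mathsf d^j\qquad(1\le j\le m+1).\tag{16}$$
Note that $b_1=k-1$ and $b_{m+1}=0$. The case $j=1$ is (15).

Let $j\ge2$ and $w=\Delta^ju_y$. Let $\mathsf u(z)$ be the polynomial of degree at most $j$ with $\mathsf u(i)=u_{y+iv}$ for $0\le i\le j$. On $[0,j]$ we have $\|\mathsf u\|_k\le C\delta$ and $\mathsf u^{(j)}=w$. For $1\le i<j$, the derivative $\mathsf u^{(i)}$ is a bounded linear combination of $i$-th differences. So $\|\mathsf u^{(i)}\|_{b_i}\le C_\delta\mathsf d^i$. Now
$$\dot w=\int_{[0,1]^j}(\tilde F\circ\mathsf u)^{(j)}(z_1+\dots+z_j)\,dz,$$
and we expand the integrand by the chain rule.

* The terms $d^q\tilde F(\mathsf u)(\mathsf u^{(j_1)},\dots,\mathsf u^{(j_q)})$ with $q\ge2$ are at most $C_\delta\mathsf d^j$ in $Y^{b_j}$. This follows from Lemma 1, since $b_{j_i}\ge b_j+2$, and from (10).
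* The damping part of $d\tilde F(\mathsf u)w$ is at most $5\nu\|w\|_{b_j}$.
* Since $w$ is a difference of two $(j-1)$-th differences,
$$\|(A(\mathsf u)-A(u_y))w\|_{b_j}\le C\|\mathsf u-u_y\|_{b_j+1}\|w\|_{b_j+1}\le C_\delta\,\mathsf d\cdot\mathsf d^{j-1}.$$

Thus (13) holds with $b=b_j$ and $f=C_\delta\mathsf d^j$. Since $\Pi'w(0)=0$ and $j\gamma\le\mu/2$, Lemma 5 gives (16).

At $t=0$ we get $\|\Delta^jf^{cs}(y)\|\le C_\delta\|v\|_{k+1}^j$ for $1\le j\le m+1$. Restrict $f^{cs}$ to a finite-dimensional subspace and mollify it. By polarization, its derivatives of orders $1,\dots,m+1$ are multilinear maps with norms bounded independently of the subspace and the mollifier.

So each restriction is $C^{m,1}$, with uniform bounds. The directional derivatives of $f^{cs}$ up to order $m$ are therefore bounded multilinear maps that are Lipschitz in operator norm. Hence $f^{cs}$ is $C^{m,1}$ in the Fréchet sense.

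For tangency, boundedness of $u_y$ gives
$$f^{cs}(y)=-\int_0^\infty e^{-tL}\,\Pi^+(\tilde F-L)(u_y(t))\,dt.$$
We have $\|\Pi^+(\tilde F-L)(u)\|\le C_\delta\|u\|_1^2$. By (15) with $\tilde u=0$, and since $2\gamma<\mu$, it follows that $\|f^{cs}(y)\|\le C_\delta\|y\|_{k-1}^2$.

### 3.5. Conclusion

Let $U$ be an open ball about $0$ in $Y^{k+1}$, of radius at most $\delta$. The graph $M^{cs}$ is the set of points of $U$ that are data of trapped solutions. A solution of (1) in $U$ is a small solution of (9). Removing an initial segment from a trapped solution, or attaching a small segment before it, gives a trapped solution. So $M^{cs}$ is locally invariant in both time directions.

For (b), apply (14) to $w=u-u_y$, where $y=\Pi'u(0)$. Here $f=0$ and $Z(0)=0$, so
$$\tfrac d{dt}(P-Z)\ge\tfrac\mu2(P-Z).$$
Thus $P(0)e^{\mu T/2}\le P(T)\le C\delta$.

The involution $(h,\psi)\mapsto(h,-\psi)$ reverses time in (1), preserves $U$, and exchanges $E^+$ and $E^-$. Let $M^{cu}$ be the image of $M^{cs}$. Since $df^{cs}(0)=0$ and $df^{cu}(0)=0$, the implicit function theorem shows, after shrinking $U$, that $M^{cs}\cap M^{cu}$ is a $C^{m,1}$ graph over $E^c$, tangent to $E^c$. This proves Theorem A. ∎

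## 4. Nonresonance

From now on all states lie in $X^s_{\rm ax}$, and $1/\rho\notin\mathbb N$. The eigenvalues of $L$ on the mode $n\neq0$ are $\pm\mu_n$. Here $\mu_n>0$ for $|n|<1/\rho$, and $\mu_n=i\omega_{|n|}$ for $|n|>1/\rho$, where
$$\omega_n=\rho^{-3/2}\Theta(\rho n),\qquad \Theta(z)=\sqrt{z(z^2-1)\,y(z)},\qquad y=I_1/I_0.$$

Consider nonzero integers $n_1,\dots,n_p$ with sum zero, and signs $\epsilon_1,\dots,\epsilon_p$. Put $|\mathbf n|=\max|n_i|$ and $\ell_n=\sum_{|n_i|=n}\epsilon_i$. Call this list *normal* if $\ell_n=0$ for all $n>1/\rho$. Say that $\rho$ is *nonresonant up to order $p_0$* if there are $c,\tau>0$ such that every non-normal list with $p\le p_0$ satisfies
$$\Big|\sum_{n>1/\rho}\ell_n\omega_n\Big|\ge c|\mathbf n|^{-\tau}.\tag{17}$$

**Proposition 6.** *Every $\rho$ with $1/\rho\notin\mathbb N$ is nonresonant up to order $3$. Almost every $\rho$ is nonresonant up to every order.*

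*Proof.* **Order 3.** The function $I_0$ is log-convex, so $y$ is increasing. The phase speed $v_n=\omega_n/n$ satisfies $v_n^2=y(\rho n)(n-\rho^{-2}/n)$. Hence $v_{n+1}^2-v_n^2\ge y(1)$, and $v_{n+1}-v_n\ge cn^{-1/2}$.

In particular the $\omega_n$ are positive and uniformly separated. This settles lists with at most two entries of modulus above $1/\rho$. If there are three, their moduli are $a$, $b$ and $a+b$, and the left side of (17) is at least
$$\omega_{a+b}-\omega_a-\omega_b=a(v_{a+b}-v_a)+b(v_{a+b}-v_b)\ge c(a+b)^{-1/2}.$$

**The expansion of $\Theta$.** The standard Bessel asymptotics give $y\sim1-\sum_{j\ge1}a_jz^{-j}$ as $z\to\infty$. The Riccati equation $y'=1-y/z-y^2$ shows that this expansion can be differentiated. It also gives
$$a_1=\tfrac12,\qquad 2a_{j+1}=(j-1)a_j+\sum_{i=1}^ja_ia_{j+1-i}.$$
So the $a_j$ grow factorially. It follows that infinitely many coefficients of $\Theta\sim\sum_{j\ge0}c_jz^{3/2-j}$ are nonzero, since otherwise the series of $y$ would be that of a rational function.

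Let $\mathfrak d=z\,d/dz$, or $\rho\,d/d\rho$ on functions of $\rho$. Put
$$G=(\mathfrak d-\tfrac32)(\mathfrak d-\tfrac12)\Theta\sim\sum_{j\ge2}j(j-1)c_jz^{3/2-j}.$$

**A lower bound for derivatives.** Fix $p_0$ and a compact interval $\mathsf I\subset(0,1)$ containing no number $1/n$. We now write $1/\rho<n_1<\dots<n_p$ for distinct integers, and take integers $0<|\ell_i|\le p_0$. Put $f(\rho)=\sum\ell_iG(\rho n_i)$. We claim that for each $p\le p_0$ there are $d_p,\tau_p,c>0$ such that
$$\max_{0\le d\le d_p}|\mathfrak d^df(\rho)|\ge c\,n_p^{-\tau_p}\qquad\text{for all }\rho\in\mathsf I.\tag{18}$$

We use induction on $p$. Suppose first that $n_{q+1}\ge C'n_q^{2\tau_q}$ for some $q<p$, where $C'$ is large. The terms with $i>q$, and their derivatives up to order $d_q$, are $O(n_{q+1}^{-1/2})$. So (18) follows from the case of $q$ terms.

Otherwise $n_p\le Cn_1^C$. This includes the case $p=1$. Fix $2\le j_1<\dots<j_p$ with all $c_{j_a}\ne0$, and put $S_j=\sum_i\ell_in_i^{3/2-j}$. The generalized Vandermonde determinant $\det(n_i^{-j_a})$ is a nonzero rational number with denominator at most $n_p^{pj_p}$. By Cramer's rule, $\max_a|S_{j_a}|\ge cn_1^{-\tau'}$ for some fixed $\tau'$.

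Take an integer $J\ge\max(j_p,\tau'+2)$. Then
$$f(\rho)=\sum_{j=2}^Jj(j-1)c_jS_j\,\rho^{3/2-j}+O(n_1^{1/2-J})\qquad\text{in }C^J(\mathsf I).$$
The Wronskian of these powers of $\rho$ does not vanish. So (18) holds once $n_1$ is large.

Only finitely many functions $f$ remain. Each is analytic on $(1/n_1,\infty)$. None is identically zero, because its first term, and no other, blows up as $\rho\downarrow1/n_1$. So each has bounded order of vanishing on $\mathsf I$, and (18) follows by compactness.

**The measure estimate.** Let $\varphi(\rho)=\sum\ell_i\Theta(\rho n_i)$ and $D=d_p+2$. By (18), $\max_{d\le D}|\mathfrak d^d\varphi|\ge cn_p^{-\tau_p}$. All derivatives up to order $D+1$ are $O(n_p^{3/2})$. So $\mathsf I$ splits into $O(n_p^{\tau_p+3/2})$ intervals, on each of which one derivative of order at most $D$ has modulus at least $\frac c2n_p^{-\tau_p}$.

We use the standard sublevel estimate: if $|\varphi^{(d)}|\ge b$ on an interval and $d\ge1$, then $|\{|\varphi|\le\epsilon\}|\le C_d(\epsilon/b)^{1/d}$. Applied in the variable $\log\rho$, it gives
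$$|\{\rho\in\mathsf I:|\varphi(\rho)|\le n_p^{-\tau}\}|\le Cn_p^{\tau_p+3/2-(\tau-\tau_p)/D}.$$
For large $\tau$ this is summable over all choices of the $n_i$ and $\ell_i$. Each $\varphi$ has finitely many zeros in $\mathsf I$. The Borel–Cantelli lemma now gives (17) for almost every $\rho\in\mathsf I$. Countably many choices of $\mathsf I$ and $p_0$ finish the proof. ∎

## 5. Low frequencies

In §§5–6, $s\in\frac32\mathbb N$ is large, and $u$ is a solution in $X^s_{\rm ax}$ on $[0,T]$ with
$$\sup_t\|u(t)\|_{X^s}\le\alpha\le\alpha_0(s).$$
Constants may depend on $s$, but not on $u$, $\alpha$ or $T$. The letter $P$ with a subscript denotes a sharp frequency projection.

**Proposition 7.** *Let $\rho$ be nonresonant up to order $p_0\geq3$. There is $\nu_0$, independent of $s$, such that for $s\ge\nu_0$ and $K\ge1$,*
$$\|P_{<K}\Pi^cu(t)\|_{X^s}^2\le C\|u(0)\|_{X^s}^2+CK^{\nu_0}\big(\alpha^3+t\alpha^{p_0+1}\big).$$

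*Proof.* The coordinates $z_n^\pm=\mu_n\hat h(n)\pm g_n\hat\psi(n)$ satisfy $\dot z_n^\pm=\pm\mu_nz_n^\pm$ under the linear flow. This change of coordinates and its inverse have polynomially bounded coefficients.

Let $\mathcal P_p$ be the space of formal sums of monomials $z_{n_1}^{\epsilon_1}\cdots z_{n_p}^{\epsilon_p}$ with $\sum n_i=0$, whose coefficients are bounded by a constant times a power of $|\mathbf n|$. The Hamiltonian is analytic on $Y^1$ and translation invariant, so its Taylor terms $\mathcal H_p$ lie in $\mathcal P_p$.

Normalize the Poisson bracket so that $\{f,\mathcal H\}=df\cdot F$. In the bracket of two monomials, the contracted frequency is determined by the remaining ones and is at most the sum of their moduli. So each coefficient of a bracket is a finite sum, and $\{\mathcal P_p,\mathcal P_q\}\subset\mathcal P_{p+q-2}$.

We have $\mathcal H_2=\sum_{n\ge1}\mathcal I_n$, where $\mathcal I_n=\kappa_n|\hat h(n)|^2+g_n|\hat\psi(n)|^2$. A monomial $\mathsf z$ satisfies $\{\mathsf z,\mathcal I_n\}=\ell_n\mu_n\mathsf z$. So normal monomials commute with every $\mathcal I_n$ with $n>1/\rho$. For a non-normal monomial, (17) bounds the imaginary part of $\sum\ell_n\mu_n$ from below in modulus.

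We can therefore solve the homological equations successively, with solutions $\chi_p\in\mathcal P_p$ for $3\le p\le p_0$. This gives a formal Poisson automorphism
$$\mathcal T=e^{\{\cdot,\chi_{p_0}\}}\cdots e^{\{\cdot,\chi_3\}}$$
such that $\mathcal T\mathcal H$ contains only normal monomials up to degree $p_0$. No convergence is needed.

For $n>1/\rho$, let $\mathcal J_n$ be the part of $\mathcal T^{-1}\mathcal I_n$ of degree at most $p_0$. Then $\mathcal J_n-\mathcal I_n$ starts at degree $3$, and $\{\mathcal J_n,\mathcal H\}$ starts at degree $p_0+1$. The coefficients of $\mathcal J_n$ are bounded by a fixed power of $|\mathbf n|$, uniformly in $n$.

Since the frequencies in a monomial sum to zero, at least two of them have modulus at least $|\mathbf n|/p_0$. A bracket removes only one factor from each monomial. So every monomial of $\mathcal J_n$ has $|\mathbf n|\ge cn$.

Use $|\hat w(j)|\le C|j|^{3/2-s}\|w\|_{X^{s-3/2}}$ for the two largest frequencies, and sum over all monomials. The multilinear forms of $\mathcal J_n$ then have norm at most $Cn^{\nu_1-2s}$ on $X^{s-3/2}$ for $s\ge\nu_1$, where $\nu_1$ does not depend on $s$.

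Consequently $d\mathcal J_n(u)F(u)$ is analytic and $O(n^{\nu_1-2s})$ on a fixed complex ball of $X^s_{\rm ax}$. Its Taylor series is $\{\mathcal J_n,\mathcal H\}$. By the Schwarz lemma,
$$\Big|\frac d{dt}\mathcal J_n(u)\Big|\le Cn^{\nu_1-2s}\alpha^{p_0+1}.$$
Also $|\mathcal J_n(u)-\mathcal I_n(u)|\le Cn^{\nu_1-2s}\alpha^3$. Finally,
$$\sum_{1/\rho<n<K}n^{2s}\mathcal I_n\simeq\|P_{<K}\Pi^cu\|_{X^s}^2.$$
The proposition follows with $\nu_0=\nu_1+1$. ∎

## 6. High frequencies

**Proposition 8.** *Let $M\ge1$ be an integer and let $s$ be large enough in terms of $M$. For all sufficiently large dyadic $K$ and $0\le t\le\min(T,K^M)$,*
$$\|P_{\ge K}u(t)\|_{X^s}\le C\|u(0)\|_{X^s}+C(\alpha+K^{-1/2})\,\alpha.$$

We first record the action of $\mathcal G$ on oscillating functions. Primes denote $x$-derivatives.

**Lemma 9.** *For each $J$ there is $d$ with the following property. Let $R-\rho$ (real) and $\vartheta-x$ (complex) be smooth, periodic, and small in $C^d$. Let $n\ge1$ be an integer with $n|\operatorname{Im}\vartheta|\le1$. Then*
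$$\mathcal Ge^{in\vartheta}=e^{in\vartheta}\Big(nR\vartheta'+\sum_{j=1}^Jn^{1-j}G_j\Big)+O_{L^2}(n^{-J}),$$
*where each $G_j$ is a fixed smooth function of $R$, $\vartheta'$ and finitely many of their derivatives.*

*Proof.* With $z=r-R(x)$, the Laplacian is $\partial_z^2+(\partial_x-R'\partial_z)^2+(R+z)^{-1}\partial_z$. Put $Z=nz$, conjugate by $e^{in\vartheta}$, and expand in powers of $1/n$. The leading operator is
$$n^2\big(\partial_Z^2+(i\vartheta'-R'\partial_Z)^2\big).$$
It has the simple characteristic root $\varkappa=\vartheta'/(1-iR')$, whose real part is near $1$.

Every operator in the expansion preserves the class of functions $p(x,Z)e^{\varkappa Z}$ with $p$ polynomial in $Z$. Start with $p_0=1$. Since the root is simple, the successive equations have unique polynomial solutions $p_j$ with $p_j(x,0)=0$.

Multiply $e^{in\vartheta}\sum_{j\le J+1}n^{-j}p_je^{\varkappa Z}$ by a cut-off in $z$ that equals $1$ near the surface and vanishes near the axis. The result has trace $e^{in\vartheta}$ and Laplacian $O(n^{-J})$. By the $H^2$ elliptic estimate, its normal derivative differs from that of the harmonic extension by $O_{L^2}(n^{-J})$.

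It remains to apply $R\big((1+R'^2)\partial_z-R'\partial_x\big)$ at $z=0$. The leading term is $nR\vartheta'e^{in\vartheta}$. ∎

*Proof of Proposition 8.* Fix a dyadic $\lambda\ge K$ and put
$$J=2M+14,\qquad\lambda_*=\lambda^{1-1/s},\qquad a=P_{\le\lambda_*}u,\qquad w=u-a.$$
We take $K$ so large that $\lambda_*<\lambda/8$. From now on $A=A(a)$, and all coefficients are evaluated at $a$. We have
$$\|w\|_1\le C\alpha\lambda^{5/2-s},\qquad \dot w=Aw+\big(F(a)-\dot a\big)+O_{Y^0}(\|w\|_1^2).\tag{19}$$

**Step 1: slow functions.** Call $f(t,x)$ *$d$-slow* if there is a constant $f_0$, independent of $u$ and $\lambda$, such that
$$|\partial_t^i\partial_x^j(f-f_0)|\le C_j\,\alpha\,\lambda_*^{\max(j-d,0)}\qquad(0\le i\le d,\ j\ge0).$$
This property is preserved by smooth functions, by $x$-means, and by mean-zero primitives of mean-zero functions. One differentiation lowers $d$ by one.

By (1) and Lemma 1, $\|\partial_t^iu\|_{X^{s-3i/2}}\le C\alpha$ for $i\le d$ if $s\ge3d+6$. Hence $a$ satisfies the bounds above, with the $Y^2$ norm in place of the modulus. The maps $R,V,\beta,e,F$ are analytic on $Y^2$ and commute with translations. By the chain rule, their values at $a$ are $d$-slow.

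The construction below loses a number of derivatives that depends only on $J$. We take $d$, and then $s$, large enough, and simply say *slow*.

**Step 2: WKB solutions.** By (4), in terms of the good unknown, $\dot W=AW$ reads
$$\zeta_t+(V\zeta)'=\mathcal G\phi,\qquad \phi_t+V\phi'=(\mathsf m\zeta')'+\mathsf c\,\zeta.\tag{20}$$
Here $\mathsf m=R^{-1}(1+R'^2)^{-3/2}$ and $\mathsf c$ is slow.

For $n\in\mathcal N:=\mathbb Z\cap[\lambda/4,4\lambda]$, put $\hbar=n^{-1/2}$. We look for
$$\phi=\Gamma e^{in\vartheta},\qquad\zeta=\hbar q\phi,\qquad\Gamma(t)=\exp\Big(i\hbar^{-3}\int_0^t\Omega\Big),\qquad(\vartheta,q,\Omega)=\sum_{j=0}^J\hbar^j(\vartheta_j,q_j,\Omega_j).$$
The coefficients do not depend on $n$, and $\Omega_j$ depends only on $t$. The functions $\vartheta_0-x$ and $\vartheta_j$, $j\ge1$, are periodic with mean zero.

Put $\tau=\Omega+\hbar(\vartheta_t+V\vartheta')$. Replacing $\mathcal G$ by the expansion of Lemma 9 turns (20) into
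$$i\tau q+\hbar^3\big(q_t+(Vq)'\big)=R\vartheta'+\sum_{j=1}^J\hbar^{2j}G_j,$$
$$i\tau=(i\vartheta'+\hbar^2\partial_x)\,\mathsf m\,(i\vartheta'+\hbar^2\partial_x)q+\hbar^4\mathsf cq.$$

At order $\hbar^0$ we take, for either sign,
$$\ell=\int\sqrt{1+R'^2}\,dx,\qquad\vartheta_0'=\frac{\sqrt{1+R'^2}}\ell,\qquad\Omega_0=\pm\ell^{-3/2},\qquad q_0=-\frac{iR\vartheta_0'}{\Omega_0}=\mp i\rho+O(\alpha).$$
At order $\hbar^j$, for $1\le j\le J$, the equations are
$$\frac{\Omega_j}{\Omega_0}+\frac{q_j}{q_0}-\frac{\vartheta_j'}{\vartheta_0'}=f_j,\qquad\frac{\Omega_j}{\Omega_0}-\frac{q_j}{q_0}-2\frac{\vartheta_j'}{\vartheta_0'}=\tilde f_j,$$
where $f_j$ and $\tilde f_j$ are slow functions determined by the earlier terms.

Add the two equations, multiply by $\vartheta_0'$, and integrate in $x$. This determines $\Omega_j$. The sum of the equations then determines $\vartheta_j'$, which has mean zero, and the first equation determines $q_j$. All these terms are slow. In particular, $\vartheta_0-x$ and the $\vartheta_j$ with $j\ge1$ are $O(\alpha)$, with as many derivatives as we need.

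Since $f_1=\tilde f_1=-(\partial_t\vartheta_0+V\vartheta_0')/\Omega_0$ is real, $\vartheta_1$ is real. Thus $n\operatorname{Im}\vartheta=O(\alpha)$, and Lemma 9 applies. So (20) holds up to $O_{L^2}(|\Gamma|\hbar^{J-2})$.

In the original unknowns, this approximate solution is $\Gamma U_n$, where
$$U_n=e_n\,(\hbar q,\ 1+\hbar\beta q),\qquad e_n=e^{in\vartheta}.$$
For $j\notin[n/2,2n]$, the real phase $n\vartheta_0+\sqrt n\,\vartheta_1-jx$ has derivative at least $c(\lambda+|j|)$ in modulus. The remaining factors are slow. Each integration by parts therefore gains $\lambda_*/(\lambda+|j|)\le(\lambda+|j|)^{-1/s}$. Hence, for every $p$,
$$|\hat U_n(j)|+|\partial_t\hat U_n(j)|\le C_p(\lambda+|j|)^{-p}\qquad(j\notin[n/2,2n]).\tag{21}$$
So $W=\Gamma\,(U_n-\hat U_n(0))$ has mean zero and satisfies
$$\|\dot W-AW\|_{L^2}\le C|\Gamma|\hbar^{J-2}\le C|\Gamma|\lambda^{-M-6}.\tag{22}$$

**Step 3: the amplitude stays bounded.** The $\Omega_j$ may be complex, so we must control $|\Gamma|$. We have
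$$\sigma(U_n,\bar U_n)=2i\hbar\int|e_n|^2\operatorname{Im}q,$$
and so $|\sigma(W,\bar W)|\simeq\hbar|\Gamma|^2$. By (5) and (22),
$$\Big|\frac d{dt}\sigma(W,\bar W)\Big|\le C|\Gamma|^2\lambda^{-M-6}\le C\lambda^{-M-5}|\sigma(W,\bar W)|.$$
Since $\Gamma(0)=1$, we get $|\Gamma(t)|\simeq1$ for $t\le\min(T,\lambda^M)$.

**Step 4: almost conserved pairings.** By (5) and (19),
$$\frac d{dt}\sigma(W,w)=\sigma(\dot W-AW,w)+\sigma\big(W,F(a)-\dot a\big)+O(\|w\|_1^2).$$
The function $F(a)-\dot a$ is slow, with constant $f_0=0$. Its Fourier coefficients are therefore $O(\alpha)$, and they are $O(\alpha\lambda^{-p})$ on $|j|\ge\lambda/8$, for every $p$. By (21), the middle term is $O(\alpha\lambda^{-p})$ for every $p$. By (19) and (22), the other two terms are $O(\alpha\lambda^{-s-M-3})$ if $s\ge M+8$.

Let $v=\tilde P_\lambda u$ be the projection of $u$ on $\lambda/8\le|j|\le8\lambda$. Put $Z_n^\pm=\sigma(\bar U_n,v)$, where the sign is that of $\Omega_0$. Since $w$ is real, (21) and Step 3 give
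$$|Z_n^\pm(t)|\le C|Z_n^\pm(0)|+C\alpha\lambda^{-s-3}\qquad\big(n\in\mathcal N,\ t\le\min(T,\lambda^M)\big).\tag{23}$$

**Step 5: the pairings control the solution.** Fix $t$ and the sign. Choose a real $\varsigma\in C_c^\infty(\frac18,8)$ equal to $1$ on $[\frac14,4]$. Extend $e_n$ to all $n\in\mathbb Z$ by
$$e_n=\exp\Big(in\vartheta_0+i\varsigma(n/\lambda)\sum_{j=1}^Jn^{1-j/2}\vartheta_j\Big),$$
where the second term is omitted for $n\le0$. Define $S:\ell^2(\mathbb Z)\to L^2$ by $Sc=\sum c_ne_n$.

The function $n\mapsto\varsigma(n/\lambda)\sqrt n$ is Lipschitz, uniformly in $\lambda$. So $e_n\bar e_l=e^{i(n-l)y(x)}b(x)$, where $y-x$ is real and $O_{C^3}(\alpha)$, and $b=1+O_{C^2}(\alpha)$. Change variables to $y$ and integrate by parts twice. This gives
$$\int e_n\bar e_l=\delta_{nl}+O\big(\alpha(1+|n-l|)^{-2}\big).$$
Thus $S^*S=1+O(\alpha)$. Also $S$ is a finite-rank perturbation of the isomorphism $c\mapsto\sum c_ne^{in\vartheta_0}$. It is therefore invertible, and $SS^*=1+O(\alpha)$.

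Let $P_\lambda^+$ be the projection on $\lambda\le j<2\lambda$. For such $j$ and for $n\notin\mathcal N$, two integrations by parts give $|\hat e_n(j)|\le C(\lambda+|n|)^{-2}$. So $P_\lambda^+S\mathbf 1_{\mathcal N^c}$ has Hilbert–Schmidt norm $O(\lambda^{-1})$. With $S_{\mathcal N}=S\mathbf 1_{\mathcal N}$, we conclude that
$$\|P_\lambda^+f\|_{L^2}\le C\|S_{\mathcal N}^*f\|_{\ell^2}+C(\alpha+\lambda^{-1})\|f\|_{L^2}.\tag{24}$$

Let $D=-i\partial_x$, and let $\mathsf n$ be multiplication by $n$ on $\ell^2$. For $n\in\mathcal N$ we have $(D-n)e_n=n(\vartheta'-1)e_n$. The factor $n(\vartheta'-1)$ is a finite sum of powers of $n$ times $n$-independent functions of size $O(\alpha)$. So $\|DS_{\mathcal N}-S_{\mathcal N}\mathsf n\|\le C\alpha\lambda$. Duhamel's formula then gives
$$\|e^{izD/\lambda}S_{\mathcal N}-S_{\mathcal N}e^{iz\mathsf n/\lambda}\|\le C\alpha|z|\qquad(z\in\mathbb R).$$
By Fourier inversion, for each fixed $\mathsf g\in C_c^\infty(\mathbb R)$,
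$$\|\mathsf g(D/\lambda)S_{\mathcal N}-S_{\mathcal N}\,\mathsf g(\mathsf n/\lambda)\|\le C\alpha.\tag{25}$$

Write $v=(\zeta,\pi)$, so that $\|v\|_{X^{-1}}\simeq\|\zeta\|_{L^2}+\lambda^{-1/2}\|\pi\|_{L^2}$. By definition,
$$Z_n^\pm=\int\bar e_n\big(\hbar\bar q\,\pi-\zeta-\hbar\beta\bar q\,\zeta\big).$$
Expand $\bar q$ in powers of $\hbar$, and use $\bar q_0=\pm i\rho+O(\alpha)$ and the boundedness of $S^*$. Then apply (25) with a real $\mathsf g$ equal to $|z|^{-1/2}$ on $\frac18\le|z|\le8$. With $f^\pm=\zeta\mp i\rho|D|^{-1/2}\pi$, we obtain
$$\|Z^\pm+S_{\mathcal N}^*f^\pm\|_{\ell^2(\mathcal N)}\le C(\alpha+\lambda^{-1/2})\|v\|_{X^{-1}}.\tag{26}$$
In particular $\|Z^\pm\|_{\ell^2}\le C\|v\|_{X^{-1}}$.

Let $P_\lambda$ be the projection on $\lambda\le|j|<2\lambda$. Since $u$ is real,
$$\|P_\lambda u\|_{X^{-1}}\le C\sum_\pm\|P_\lambda^+f^\pm\|_{L^2}.$$
Combine this with (23), (24) and (26), and multiply by $\lambda^{s+1}$:
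$$\|P_\lambda u(t)\|_{X^s}\le C\|\tilde P_\lambda u(0)\|_{X^s}+C(\alpha+\lambda^{-1/2})\|\tilde P_\lambda u(t)\|_{X^s}+C\alpha\lambda^{-3/2}.$$
Taking the $\ell^2$ norm over dyadic $\lambda\ge K$ proves the proposition. ∎

## 7. Proof of Theorem B

In both cases, Proposition 6 shows that $\rho$ is nonresonant up to some order $p_0\geq3$ with $N<p_0-1$. We choose the parameters in the following order.

1. Take $\nu_0$ from Proposition 7.
2. Take $\eta>0$ with $\eta\nu_0<\min(1,\,p_0-1-N)$.
3. Take an integer $M\ge N/\eta$.
4. Take $s\ge\max(\nu_0,s_m)$, large enough for Proposition 8.

Let $K$ be dyadic with $\varepsilon^{-\eta}\le K<2\varepsilon^{-\eta}$. Then $K^M\ge\varepsilon^{-N}$.

Fix any $C'\ge1$. Suppose that the solution with data $u_0\in M^{cs}$ exists on $[0,T]$, where $T\le\varepsilon^{-N}$, and satisfies $\|u\|_{X^s}\le\alpha:=C'\varepsilon$ there. For small $\varepsilon$ it stays in $U$, and hence on $M^{cs}$.

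Tangency gives $\|\Pi^+u(t)\|\le C\alpha^2$. Duhamel's formula on $E^-$ gives $\|\Pi^-u(t)\|\le C\varepsilon+C\alpha^2$. Together with Propositions 7 and 8, this yields
$$\|u(t)\|_{X^s}\le C\varepsilon+C(\alpha+K^{-1/2})\alpha+CK^{\nu_0/2}\big(\alpha^3+\varepsilon^{-N}\alpha^{p_0+1}\big)^{1/2}.$$
By the choice of $\eta$, the last two terms are $o(\varepsilon)$ as $\varepsilon\to0$ with $C'$ fixed. So there is $C_*\ge1$, independent of $C'$, such that $\|u(t)\|_{X^s}\le C_*\varepsilon$ on $[0,T]$ whenever $\varepsilon\le\varepsilon_0(C')$.

Take $C'=C_0C_*$, where $C_0$ is the constant of (LWP) for the $X^s$ norm. If the bound $C_*\varepsilon$ holds up to some time, (LWP) extends the solution by one unit of time with the bound $C'\varepsilon$. The estimate above then restores the bound $C_*\varepsilon$. By induction we reach the time $\varepsilon^{-N}$.

If $u_0\in M^c$, apply this also to the time-reversed data. Local invariance keeps the solution on $M^c$. ∎
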